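\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\spr}{spr}

\newtheorem{thm}{Theorem}
\newtheorem{result}{Result}[section]
\newtheorem{lem}[result]{Lemma}
\newtheorem{prp}[result]{Proposition}
\newtheorem{cor}[result]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[result]{Remark}

\title[Van der Waerden numbers with three or more colors]{Lower bounds for van der Waerden numbers with three or more colors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $w(k;r)\ge \exp(k^{(3r-2)/4-o(1)})$ for every fixed $r\ge 3$, and that $O(\log k)$ colors already give a bound of $\exp(k^{c\log k})$.
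\end{abstract}

\maketitle

\section{Introduction}\label{intro}

For real $N\ge 1$, let $[N]$ be the set of positive integers not exceeding $N$. All logarithms are natural.

The van der Waerden number $w(k;r)$ is the least $N$ for which every $r$-coloring of $[N]$ contains a monochromatic arithmetic progression of length $k$. We are concerned with its growth in $k$. Gowers \cite{gowers} gave an upper bound in the form of a tower of exponentials of bounded height. From below, Erd\H{o}s and Lov\'asz \cite{el} obtained $r^{k-1}/4k$, and Hunter \cite{hunter} raised the base of the exponential for $r\ge5$, proving
\[w(k;r)>(a3^b)^{(1-o_r(1))k}\qquad\text{when } r=a+3b,\ a\in\{2,3,4\}.\]
The growth is now known to be superexponential. Fox and Hunter \cite{fh} showed that $w(k;3)>2^{k(\log^*k)/4}$ for large $k$, and that $w(k;r)\ge r^{(1-\epsilon)k\log k}$ when $r\ge(\log k)^{3/\epsilon}$ and $k\ge k_0(\epsilon)$. A preprint of OpenAI \cite{openai} then established
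\[w(k;r)>k^{ck\lfloor\log_2r\rfloor},\qquad c=10^{-5},\]
for all $r\ge2$ and all large $k$.

These results can also be phrased through the inverse function $f_r(N)$, the least $k$ with $w(k;r)>N$. For fixed $r$, the best of them gives $f_r(N)=O(\log N/\log\log N)$.

Each of the lower bounds above has the form $\exp(k^{1+o(1)})$ as long as $r\le k^{O(1)}$. We show that every color after the second raises the exponent of $k$ by $3/4$.

\begin{thm}\label{main}
There is an absolute constant $k_0$ such that, for all $k\ge k_0$ and $r\ge 2$,
\[w(k;r)>\exp\left(\frac{k^{(3r-2)/4}}{(8^r\log k)^{40r}}\right).\]
In particular, for fixed $r$ we have $f_r(N)\le(\log N)^{4/(3r-2)+o(1)}$.
\end{thm}

For example, $w(k;3)\ge\exp(k^{7/4-o(1)})$ and $w(k;4)\ge\exp(k^{5/2-o(1)})$. The theorem also allows $r$ to grow.

\begin{cor}\label{many}
Let $k$ be sufficiently large. If $3\le r\le(\log k)/1000$, then $w(k;r)>\exp(k^{r/2})$. If $r\ge(\log k)/1000$, then $w(k;r)>\exp(k^{(\log k)/3000})$.
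\end{cor}

\begin{rmk}
The canonical van der Waerden number is at least $w(k;k-1)$, hence at least $\exp(k^{(\log k)/3000})$. The bound obtained in \cite{fh} was $k^{(1-o(1))k\log k}$. Also, the largest class of our three-coloring is a set of density at least $1/3$, in an interval of length $\exp(k^{7/4-o(1)})$, with no $k$-term progression. This passes the bottleneck for dense sets described in the introduction of \cite{fh}.
\end{rmk}

\begin{rmk}
Theorem~\ref{main} is weaker than \cite{openai} when $r=2$, and we have nothing new for two colors. For $r\ge3$, the natural target for our approach is $w(k;r)\ge\exp(k^{r-1-o(1)})$. We do not reach it; Remark~\ref{limit} explains where the argument stops.
\end{rmk}

We prove Theorem~\ref{main} by repeatedly giving up one color to shorten the interval. Each step constructs a map $\Phi:[N]\to[N']$, with $\log N'\approx k^{-3/4}\log N$, and forbids one color at each point of $[N]$. A polynomial progression then either passes through points forbidding each of the $r$ colors, or is sent by $\Phi$ to another non-constant polynomial progression.

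Several ingredients come from earlier work. The map $\Phi$ is built from sums of squares, as in Behrend \cite{behrend}, and iterating such maps while the degree doubles is the idea of Rankin \cite{rankin}. Our largest debt is to \cite{openai}, which proves an alternative of the above kind for linear progressions and one sum of squares. From it we take the partition of the circle that is graded near its cuts, the dilation that removes small primes from denominators (dilations also appear in \cite{fh}), and the use of the local lemma with pattern counts anchored at one label. Section~\ref{mach} adapts these tools to polynomials. Paying for a step by adding colors, rather than multiplying them, is in the spirit of \cite{hunter}.

The new points are that such an alternative can be iterated at the price of one color each time, and that three sums of squares can be nested within a single step. For the latter, we let the dilation vary from point to point. This is done in Section~\ref{trick}.

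\section{Preliminaries}\label{prelim}

Implied constants are absolute, and $k$ is always assumed to be large in terms of them. Until Section~\ref{final}, we fix an integer $B$ with $\log k\le B\le k^{1/50}$; powers of $B$ will absorb all minor factors. Put
\[u=\lceil k^{1/4}\rceil,\qquad D=\lfloor u/B^{10}\rfloor,\qquad Q=\exp(e^B).\]
Note that $u^4/2\le k\le u^4$, that $u\ge B^{12}$, and that $D\ge B^2$.

For $1\le s<k$, an \emph{$s$-sequence} is a function $P:[k]\to\Z$ given by a real polynomial of degree at most $s$, with which we identify it. It is \emph{non-trivial} if it is not constant. Every $s$-sequence is an integer combination of the functions $j\mapsto\binom jt$, $0\le t\le s$.

Let $F$ be a function on a non-empty set $J\subset[k]$. Its \emph{fibers} are the sets $F^{-1}(v)$. We call $F$ \emph{heavy} if some fiber has more than $B^2$ elements, and \emph{light} otherwise. Its \emph{spread} is
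\[\spr(F)=\frac{|J|}{\max_v|F^{-1}(v)|}.\]
If the value of $F$ determines the value of $F'$, then $\spr(F)\ge\spr(F')$. If $J'\subset J$ has $|J'|\ge\theta|J|$, then $\spr(F|_{J'})\ge\theta\spr(F)$.

\subsection{Basic facts}

Our counting arguments rest on the following standard bound.

\begin{lem}\label{signs}
Let $\ell_1,\dots,\ell_n$ be affine functions on $\R^m$. As $\theta$ ranges over $\R^m$, the set $\{t:\ell_t(\theta)\ge0\}$ takes at most $(n+1)^m$ values.
\end{lem}
\begin{proof}
Pick one point $\theta$ for each set that occurs, and add a sufficiently small positive constant to every $\ell_t$. The chosen points now lie in distinct open regions of an arrangement of at most $n$ hyperplanes. There are at most $\sum_{i\le m}\binom ni\le(n+1)^m$ such regions.
\end{proof}

All of our random choices, except one simple union bound at the end, will be made through the next lemma. Let $V$ and $\Omega$ be finite sets and let $\pi$ be a probability distribution on $\Omega$. A \emph{test} is a pair $(F,\omega)$, where $F:J\to V$ for some non-empty $J\subset[k]$, and $\omega\in\Omega$. It \emph{involves} the values of $F$, and its \emph{strength} is $\pi(\omega)\spr(F)$. A map $g:V\to\Omega$ \emph{passes} the test if $g(F(j))=\omega$ for at least $\pi(\omega)|J|/2$ elements $j\in J$.

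\begin{lem}\label{tests}
Let $\cT_1,\dots,\cT_4$ be sets of tests. Suppose, for each $i$, that every test in $\cT_i$ has strength at least $u^i/B^4$, and that every $v\in V$ is involved in at most $\exp(O(u^i/B^5))$ tests of $\cT_i$. Then some $g:V\to\Omega$ passes all of these tests.
\end{lem}
\begin{proof}
Choose the values $g(v)$ independently according to $\pi$. For a test $(F,\omega)$, divide the number of $j$ with $g(F(j))=\omega$ by the size of the largest fiber. The result is a sum of independent $[0,1]$-valued variables, and its mean is the strength. By Chernoff's bound, a test in $\cT_i$ fails with probability at most $\exp(-u^i/8B^4)$. Hence the failure probabilities of the tests involving a given $v$ sum to at most
\[\sum_{i=1}^4\exp(-u^i/16B^4)\le\frac1{8k}.\]

Call two failure events adjacent if their tests involve a common value. The Lov\'asz local lemma (see \cite[Lemma~5.1.1]{as}) says that all of them can be avoided if there are $x_E\in[0,1)$ with $\P(E)\le x_E\prod_{E'\sim E}(1-x_{E'})$ for every $E$. Take $x_E=2\P(E)$. A test involves at most $k$ values, so the product is at least $3/4$, and the condition holds.
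\end{proof}

\section{General machinery}\label{mach}

A \emph{mesh} is a partition of $\R/\Z$ into finitely many half-open arcs $[c,c')$, whose endpoints we call \emph{cuts}. A \emph{lift} of an arc is a real interval that projects bijectively onto it. For a positive integer $\lambda$, the mesh $\lambda^{-1}\cA$ has a cut at $x$ exactly when $\cA$ has a cut at $\lambda x$.

Put $\eta=e^{-2B^2}$. The \emph{graded refinement} $\cA^*$ of $\cA$ is obtained by cutting each arc at its midpoint, and at every point whose distance to the nearer endpoint is $(1+\eta)^t/Q$ for an integer $t\ge0$. This breaks each arc of $\cA$ into $O(\eta^{-1}\log Q)\le e^{3B^2}$ pieces. Each piece has length at most $1/Q$, or else at most $\eta$ times its distance to the endpoints of the original arc.

\begin{lem}\label{interp}
Let $P$ be an $s$-sequence with $s\le B$, and let $q\le Q$ be a positive integer. Suppose that $j_0<\dots<j_s$ are elements of $[k]$ such that all the points $P(j_t)/q$ lie, modulo $1$, in one arc $I$ of $\cA^*$. Put $h=\prod_{t<t'}(j_{t'}-j_t)$, so that $h\le e^{B^3}$ and $h$ has no prime factor above $k$.

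Then $P/q=R+Y$ for polynomials $R,Y$ of degree at most $s$ such that:
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $hR\in\Z[X]$ and $R(j_0)\in\Z$;
\item $|Y(j)-Y(j_0)|\le e^{2B^2}|I|$ for all $j\in[k]$;
\item $Y([k])$ is contained in one lift of one arc of $\cA$.
\end{enumerate}
\end{lem}
\begin{proof}
Write $P(j_t)/q=n_t+y_t$, with $n_t\in\Z$ and all $y_t$ in one lift of $I$. Let $R$ and $Y$ interpolate the values $n_t$ and $y_t$ at the nodes $j_t$. Each Lagrange basis polynomial lies in $h^{-1}\Z[X]$ and is bounded by $k^s$ on $[k]$. This gives (1), and also (2), because
\[|Y(j)-y_0|\le(s+1)k^s|I|<\eta^{-1}|I|\qquad(j\in[k]).\]
If $|I|\le1/Q$, then $I$ contains only one multiple of $1/q$, so $Y$ is constant. Otherwise $\eta^{-1}|I|$ is at most the distance from $I$ to the endpoints of the arc of $\cA$ containing it. In both cases (3) follows.
\end{proof}

\subsection{Layers}

For a set $\cP$ of primes not exceeding $k$, define
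\[\Pi(\cP)=\prod_{p\in\cP}p^{2B^3}.\]
Then $\log\Pi(\cP)\le2B^4|\cP|$. Moreover, $\Pi(\cP)$ is divisible by every positive integer $d\le e^{B^3}$ whose prime factors lie in $\cP$.

Let $1\le N\le Q$. A \emph{layer} on $[N]$ is specified by a \emph{threshold} $z\in[2,k]$ and a non-empty set $M$ of at most $u^2$ \emph{multipliers}. Each multiplier must have the form $\Pi(\cP)$, where $\cP$ contains all primes up to $z$. We attach the following objects to a layer.

Let $\lambda=\Pi(\{p:p\le z\})$. Thus $\lambda\ge2e^{B^3}$, and $\lambda$ divides every multiplier. With $x=kN^{1/D}$, use Bertrand's postulate to choose primes $q_i\in(2^{i-1}x,2^ix]$ for $i\in[D]$. These lie in $(k,Q]$, and their product exceeds $N$. Let $\cA$ be the mesh whose cuts are the multiples of $1/\mu$ for all $\mu\in M$, and put
\[\cS=\cA^*,\qquad\cH=(\lambda^{-1}\cS)^*.\]
Each $n\in[N]$ receives two \emph{labels},
\[S(n)=(\text{arc of $\cS$ containing }\lambda n/q_i)_{i\in[D]},\qquad H(n)=(\text{arc of $\cH$ containing }n/q_i)_{i\in[D]}.\]
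Note that $H(n)$ determines $S(n)$. Finally, for $\mu\in M$ let
\[\Psi_\mu(n)=1+\sum_{i=1}^D(\lambda\mu n\bmod q_i)^2,\]
with residues taken in $\{0,\dots,q_i-1\}$. This maps $[N]$ into $[N^+]$, where
\begin{equation}\label{range}
\log N^+=\frac2D\log N+3D\le\log Q.
\end{equation}

The next lemma describes the sequences on which a label repeats many times.

\begin{lem}\label{structure}
Consider a layer on $[N]$, and a non-trivial $s$-sequence $P$ in $[N]$ with $s\le B$. Suppose that $S\circ P$ is heavy. Then there is a positive integer $d\le e^{B^3}$, with no prime factor above $k$, such that:
\begin{enumerate}[label=\textup{(\arabic*)}]
\item if $\mu\in M$ and $d\mid\mu$, then $\Psi_\mu\circ P$ is a non-trivial $2s$-sequence;
\item if a prime $p$ divides $d$, then each fiber of $S\circ P$ meets at most $s$ residue classes modulo $p$;
\item if $H\circ P$ is heavy, then $d$ has no prime factor $p\le z$; if in addition $d=1$, then $S\circ P$ is constant.
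\end{enumerate}
\end{lem}
\begin{proof}
If $H\circ P$ is light, apply Lemma~\ref{interp} to $\lambda P$ and $\cS=\cA^*$, using $s+1$ positions from a fiber of $S\circ P$. If $H\circ P$ is heavy, apply it instead to $P$ and $\cH$, using $s+1$ positions from a fiber of $H\circ P$, and multiply the result by $\lambda$. Either way we obtain
\[\lambda P/q_i=R_i+Y_i\qquad(i\in[D]),\]
where $hR_i\in\Z[X]$, $R_i(j_0)\in\Z$, and $Y_i([k])$ lies in a lift of an arc of $\cA$. Let $d$ be the least common denominator of the coefficients of all the $R_i$. It divides $h$.

When $H\circ P$ is heavy, multiplication by $\lambda$ has removed all primes $p\le z$ from the denominators, and $Y_i([k])$ lies in a lift of an arc of $\cS$. This proves (3).

For (1), we have $\mu R_i\in\Z[X]$, and $Y_i([k])\subset[b_i/\mu,(b_i+1)/\mu)$ for some integer $b_i$. Therefore
\[(\lambda\mu P(j)\bmod q_i)=q_i(\mu Y_i(j)-b_i)\qquad(j\in[k]),\]
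which is a polynomial of degree at most $s$. These $D$ polynomials are not all constant, since $\lambda\mu$ is coprime to $q_1\cdots q_D>N$ and $P$ is non-trivial. Squares have positive leading coefficients, so $\Psi_\mu\circ P$ has positive degree, at most $2s<k$.

For (2), choose $i$ so that some coefficient of $R_i$ is not $p$-integral. As $R_i(j_0)\in\Z$, this is true of a coefficient other than the constant term. Let $j,j'$ lie in the same fiber of $S\circ P$. Arcs of $\cA$ have length at most $1/\lambda$, so $R_i(j')-R_i(j)$ is at distance less than $2/\lambda\le1/h$ from an integer. It belongs to $h^{-1}\Z$, so it is an integer.

Now fix $j$, and take $e\ge1$ such that $p^e(R_i(X)-R_i(j))$ is $p$-integral and non-zero modulo $p$. Every $j'$ in the fiber of $j$ is a root of this polynomial modulo $p$, and there are at most $s$ roots.
\end{proof}

We call $d$ the \emph{denominator} of $P$ in the layer, fixing one choice for each $P$. Part (2) will be used through two observations about a set $J\subset[k]$.
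\begin{enumerate}[label=(F\arabic*)]
\item\label{one} If $J$ meets at most $B$ classes modulo a prime $p\le k$, then $|J|\le2Bk/p$.
\item\label{two} If $J$ meets at most $B$ classes modulo each of two distinct primes exceeding $u^2$, then $|J|\le B^2$. Indeed, the product of the primes exceeds $k$.
\end{enumerate}

\subsection{Counting labels}

We need two ways of counting label functions. The first gives a very small count for heavy functions through a prescribed label.

\begin{lem}\label{local}
Consider a layer on $[N]$, and let $P$ range over the $s$-sequences in $[N]$, where $s\le B$. For any given $v$:
\begin{enumerate}[label=\textup{(\arabic*)}]
\item at most $\exp(O(B^4D))$ heavy functions $S\circ P$ take the value $v$;
\item at most $\exp(O(B^4D))$ heavy functions $H\circ P$ take the value $v$;
\item among those $P$ with $S\circ P$ heavy, at most $\lambda^{(B+1)D}\exp(O(B^4D))$ functions $H\circ P$ take the value $v$.
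\end{enumerate}
\end{lem}
\begin{proof}
Let $\rho_0=1/\max M$. An interval of length $\rho_0$ contains at most $2u^2$ cuts of $\cA$. Put $\rho=\rho_0$ in (1), where the relevant mesh is $\cS$, and $\rho=\rho_0/\lambda$ in (2) and (3), where it is $\cH$. In each case the arcs of the relevant mesh have length at most $\rho$, and an interval of length $\rho$ contains at most $e^{B^3}$ of its cuts.

Let $Z_i=\lambda P/q_i$ in (1), and $Z_i=P/q_i$ in (2) and (3). Lemma~\ref{interp} gives $Z_i=R_i+Y_i$, where $Y_i([k])$ has diameter at most $2e^{2B^2}\rho$ and $mhR_i\in\Z[X]$. Here $m=1$ in (1) and (2). In (3) we divide the decomposition from (1) by $\lambda$, and $m=\lambda$.

Choose $h\le e^{B^3}$, a position $j^*$ where the value $v$ is taken, and each $R_i$ modulo $\Z[X]$. There are at most $ke^{B^3}(me^{B^3})^{(B+1)D}$ choices. Replace $R_i$ by a fixed representative of its class, and add an integer to $Y_i$ so that $R_i(j^*)+Y_i(j^*)$ lies in a fixed lift of the arc $v_i$. We still have $Z_i(j)\equiv R_i(j)+Y_i(j)\pmod 1$ on $[k]$.

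Each number $R_i(j)+Y_i(j)$ is now confined to a known interval of length $O(e^{2B^2}\rho)$, which contains $\exp(O(B^3))$ lifted cuts. So the $i$th coordinate of the label function is determined by the signs of $\exp(O(B^3))$ affine functions of the $s+1$ coefficients of $Y_i$. By Lemma~\ref{signs} there are $\exp(O(B^4))$ possibilities. Multiplying over $i$ completes the proof.
\end{proof}

The second count applies to sequences that need not be polynomials. By a \emph{list} we mean a finite list of functions $[k]\to\Z$, each bounded in absolute value by $\exp(O(B^2))$. Its \emph{span} is the set of its integer combinations. For $s\le B$, all $s$-sequences lie in the span of one list of length at most $B+1$.

\begin{lem}\label{global}
Consider a layer on $[N]$ and a list of length $m\le k$. Let $P$ range over the $[N]$-valued functions in the span of the list. Then:
\begin{enumerate}[label=\textup{(\arabic*)}]
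\item there are at most $\exp(O(mD\log\max M))$ functions $H\circ P$;
\item for each $\mu\in M$, the functions $\Psi_\mu\circ P$ are covered by the spans of $\exp(O(B^2mD))$ lists, each of length $O(m^2+mD)$.
\end{enumerate}
\end{lem}
\begin{proof}
Let the list be $F_1,\dots,F_m$, with $|F_t|\le W=\exp(O(B^2))$. Modulo $1$, the function $P/q_i$ equals $\sum_t\theta_tF_t$ for some $\theta\in[0,1)^m$. This sum takes values in $[-mW,mW]$, an interval containing at most $3mW|\cH|$ lifted cuts of $\cH$. By Lemma~\ref{signs}, the $i$th coordinate of $H\circ P$ has at most $(4kmW|\cH|)^m$ possibilities. Since $|\cH|\le\lambda u^2e^{6B^2}\max M$ and $\max M\ge\lambda\ge e^{B^3}$, this proves (1).

For (2), reduce coefficients to get $\lambda\mu P\equiv P_i\pmod{q_i}$, where $P_i=\sum_tc_{i,t}F_t$ with integers $0\le c_{i,t}<q_i$. Let $\kappa_i=\lfloor P_i/q_i\rfloor$. Then $|\kappa_i|\le mW+1$, and the argument above shows that $\kappa_i$ has at most $(4kmW)^m=\exp(O(B^2m))$ possibilities. Finally,
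\[\Psi_\mu\circ P=1+\sum_{i=1}^D(P_i-q_i\kappa_i)^2\]
lies in the span of the functions $1$, $F_tF_{t'}$, $F_t\kappa_i$ and $\kappa_i^2$.
\end{proof}

\section{A selection trick}\label{trick}

This section proves the step that we will iterate.

\begin{prp}\label{step}
Let $r,s$ be positive integers with $r\le B$ and $4s\le B$, and suppose that $k\le\log N\le e^B$. Put $G=k^{3/4}/B^{31}$. There are maps
\[\chi:[N]\to[r],\qquad\Phi:[N]\to[N^{1/G}]\]
such that, for every non-trivial $s$-sequence $P$ in $[N]$, either $\chi\circ P$ takes all $r$ values, or $\Phi\circ P$ is a non-trivial $8s$-sequence.
\end{prp}

We will compose three layers and let $\chi$ be a random function of their labels. The difficulty comes from a sequence whose denominator has a large prime factor $p$. It may have only about $p$ distinct labels, too few to pay for counting its labels in the later layers. A multiplier divisible by a high power of $p$ keeps the sequence polynomial, which makes that count cheap. However, one multiplier that does this for all $p\le k$ would create too many labels.

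So we distribute the primes among many multipliers, and let the label of a point select one of them at random. A sequence with a large prime in its denominator visits enough labels to meet the multiplier that suits it. Half of the probability is reserved for one default multiplier, which serves the sequences whose labels hardly repeat.

\begin{proof}[Proof of Proposition~\ref{step}]
\emph{Step 1: the layers.} For a prime $p\le k$, define $a(p),b(p)\in[u]$ by
\[\lceil p/u^2\rceil=(a(p)-1)u+b(p).\]
Thus $a(p)=1$ exactly when $p\le u^3$, and $a(p)=b(p)=1$ exactly when $p\le u^2$. For $\alpha,\beta\in[u]$, put
\begin{align*}
\mu_\alpha&=\Pi(\{p\le k:a(p)\in\{1,\alpha\}\}),\\
\nu_{\alpha,\beta}&=\Pi(\{p\le k:(a(p),b(p))\in\{(1,1),(1,\beta),(\alpha,\beta)\}\}).
\end{align*}
We use the following three layers.
\begin{itemize}
\item Layer 1, on $[N]$, has threshold $u^2$ and multipliers $\mu_\alpha$.
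\item Layer 2, on $[N^+]$, has threshold $u^2$ and multipliers $\nu_{\alpha,\beta}$.
\item Layer 3, on $[N^{++}]$, has threshold $u$ and the single multiplier $\Pi(\{p:p\le u\})$.
\end{itemize}
In layer $\ell$ we have $\log\max M=O(B^4u^{4-\ell})$. Write $S_\ell,H_\ell$ for its labels. Write $\Psi^1_\alpha$, $\Psi^2_{\alpha,\beta}$ and $\Psi^3$ for the sum-of-squares maps of the three layers.

In Step 3 we will choose maps $g_1,g_2$ with values in $[u]$, and $g_3$ with values in $[r]$. Given these, for $n\in[N]$ we define in turn
\[\alpha=g_1(S_1(n)),\quad n'=\Psi^1_\alpha(n),\quad\beta=g_2(S_1(n),S_2(n')),\quad n''=\Psi^2_{\alpha,\beta}(n'),\]
and then
\[L(n)=(H_1(n),H_2(n'),H_3(n'')),\qquad\chi(n)=g_3(L(n)),\qquad\Phi(n)=\Psi^3(n'').\]
Three applications of \eqref{range}, together with $\log N\ge k$, give
\[\log\Phi(n)\le\frac8{D^3}\log N+4D\le\frac{68B^{30}}{k^{3/4}}\log N\le\frac{\log N}G.\]
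So $\Phi$ has the required range.

\medskip
\emph{Step 2: counting.} From now on, $P$ ranges over the non-trivial $s$-sequences in $[N]$. For $\alpha,\beta\in[u]$, define functions on all of $[k]$ by
\[T_\alpha=\Psi^1_\alpha\circ P,\qquad U_{\alpha,\beta}=\Psi^2_{\alpha,\beta}\circ T_\alpha.\]
We abbreviate $E_i=\exp(O(u^i/B^5))$. For fixed $\alpha,\beta$, we claim the following.
\begin{enumerate}[label=(C\arabic*)]
\item\label{c1} Each of $H_1\circ P$, $H_2\circ T_\alpha$ and $H_3\circ U_{\alpha,\beta}$ has at most $E_4$ possibilities.
\item\label{c2} If $T_\alpha$ is a $2s$-sequence, then $H_2\circ T_\alpha$ and $H_3\circ U_{\alpha,\beta}$ have at most $E_3$ possibilities.
\item\label{c3} If $U_{\alpha,\beta}$ is a $4s$-sequence, then $H_3\circ U_{\alpha,\beta}$ has at most $E_2$ possibilities.
\item\label{c4} In any layer, the $4s$-sequences give at most $E_1$ heavy label functions (of either kind) that take a prescribed value.
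\item\label{c5} If $S_1\circ P$ is heavy, there are at most $E_3$ possibilities for $H_1\circ P$ that take a prescribed value.
\end{enumerate}

Indeed, by Lemma~\ref{global}(2), the functions $T_\alpha$ are covered by $\exp(O(B^3D))$ lists of length $O(BD)$. Applying it again, the functions $U_{\alpha,\beta}$ are covered by $\exp(O(B^3D^2))$ lists of length $O(B^2D^2)$. By Lemma~\ref{global}(1), the logarithms of the three counts in \ref{c1} are therefore
\[O(B^5u^3D),\qquad O(B^5u^2D^2),\qquad O(B^6uD^3).\]
Starting from a polynomial in layer 2, the same argument gives $O(B^5u^2D)$ and $O(B^5uD^2)$ for \ref{c2}. Starting in layer 3, it gives $O(B^5uD)$ for \ref{c3}. Lemma~\ref{local} gives $O(B^4D)$ for \ref{c4} and $O(B^5u^2D)$ for \ref{c5}. All the claims now follow from $D\le u/B^{10}$.

\medskip
\emph{Step 3: choosing $g_1,g_2,g_3$.} We apply Lemma~\ref{tests} three times. Each time we assign types $i\in[4]$ to certain tests (a test may have several types), and check that any value is involved in at most $E_i$ tests of type $i$. We take $\cT_i$ to consist of the tests of type $i$ that have strength at least $u^i/B^4$, and call these tests \emph{imposed}. Tests with empty domain are ignored. Choosing $\alpha$, $\beta$ or an element of $[r]$ costs a factor $\exp(O(B))$, which is absorbed in $E_i$.

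For $g_1$ and $g_2$ we use the distribution on $[u]$ with $\pi(1)=1/2$ and all other values equally likely. In particular, $\pi(\alpha)\ge1/2u$ for all $\alpha$. For $g_3$ we use the uniform distribution on $[r]$.

\emph{The map $g_1$.} The test $(S_1\circ P,\alpha)$ always has type 4, and has type 1 if $S_1\circ P$ is heavy. The required counts are \ref{c1} and \ref{c4}. Fix $g_1$ passing the imposed tests, and put
\[J_\alpha=\{j\in[k]:g_1(S_1(P(j)))=\alpha\},\qquad S^\alpha=(S_1\circ P,\ S_2\circ T_\alpha).\]

\emph{The map $g_2$.} The test $(S^\alpha|_{J_\alpha},\beta)$ has
\begin{itemize}
\item type 4 always;
\item type 3 if $S_1\circ P$ is heavy and $T_\alpha$ is a $2s$-sequence;
\item type 1 if, in addition, $S_2\circ T_\alpha$ is heavy.
\end{itemize}
This test is determined by $\alpha$, $\beta$ and the two functions $S_1\circ P$ and $S_2\circ T_\alpha$. If it involves $(v_1,v_2)$, then these functions take the values $v_1$ and $v_2$ respectively. So the counts follow from \ref{c1} for type 4, from \ref{c2} and \ref{c4} for type 3, and from \ref{c4} for type 1. Fix $g_2$ passing the imposed tests, and put
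\[J_{\alpha,\beta}=\{j\in J_\alpha:g_2(S^\alpha(j))=\beta\}.\]
On this set, $L\circ P$ agrees with $(H_1\circ P,\ H_2\circ T_\alpha,\ H_3\circ U_{\alpha,\beta})$.

\emph{The map $g_3$.} For $\omega\in[r]$, the test $((L\circ P)|_{J_{\alpha,\beta}},\omega)$ has
\begin{itemize}
\item type 4 always;
\item type 3 if $S_1\circ P$ is heavy and $T_\alpha$ is a $2s$-sequence;
\item type 2 if $T_\alpha$ is a $2s$-sequence, $U_{\alpha,\beta}$ is a $4s$-sequence, and both $H_1\circ P$ and $H_2\circ T_\alpha$ are heavy;
\item type 1 if the conditions for type 2 hold and $H_3\circ U_{\alpha,\beta}$ is heavy.
\end{itemize}
The domain $J_{\alpha,\beta}$ is determined by $\alpha$, $\beta$, $H_1\circ P$ and $H_2\circ T_\alpha$. So the counts follow from \ref{c1} for type 4, from \ref{c2} and \ref{c5} for type 3, from \ref{c3} and \ref{c4} for type 2, and from \ref{c4} for type 1.

We also give type 3 to the test $((L\circ P)|_{J_\alpha},\omega)$ whenever $S_1\circ P$ is heavy, $T_\alpha$ is a $2s$-sequence, and $U_{\alpha,\beta}$ is a $4s$-sequence for \emph{every} $\beta$. To count these tests, use \ref{c5} for $H_1\circ P$, \ref{c2} for $H_2\circ T_\alpha$, and \ref{c3} for each of the $u$ functions $H_3\circ U_{\alpha,\beta}$. This suffices because $E_2^u=E_3$. Fix $g_3$ passing the imposed tests.

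As $r\le B$, our choice of $g_3$ has the following consequence.
\begin{enumerate}[label=$(*)$]
\item\label{star} If the tests $((L\circ P)|_J,\omega)$ have type $i$ and $\spr((L\circ P)|_J)\ge u^i/B^3$, then $\chi\circ P$ takes all $r$ values.
\end{enumerate}

\medskip
\emph{Step 4: verifying the alternative.} Fix $P$. Suppose first that $S_1\circ P$ is light. The type 4 test for $g_1$ with $\alpha=1$ has strength at least $k/2B^2$, so it is imposed and $|J_1|\ge k/4$. Likewise, the type 4 test for $g_2$ with $\alpha=\beta=1$ gives $|J_{1,1}|\ge k/16$. Hence $L\circ P$ has spread at least $k/16B^2$ on $J_{1,1}$, and \ref{star} applies with $i=4$.

So assume that $S_1\circ P$ is heavy, and let $d_1$ be the denominator of $P$ in layer 1. By \ref{two}, at most one prime $p>u^2$ divides $d_1$. We choose $\alpha$ as follows.
\begin{itemize}
\item If there is such a prime, let $\alpha=a(p)$. By \ref{one}, $\spr(S_1\circ P)\ge u^2/2B$. So the type 1 test $(S_1\circ P,\alpha)$ has strength at least $u/4B$, and $|J_\alpha|\ge\pi(\alpha)k/2$.
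\item Otherwise, choose $\alpha$ with $|J_\alpha|$ as large as possible.
\end{itemize}
In both cases $d_1\mid\mu_\alpha$, so $T_\alpha$ is a non-trivial $2s$-sequence by Lemma~\ref{structure}. Also,
\[|J_\alpha|\ge k/4u\ge u^3/8.\]
If $S_2\circ T_\alpha$ is heavy, let $d_2$ be the denominator of $T_\alpha$ in layer 2. Put $H^\alpha=(H_1\circ P,\ H_2\circ T_\alpha)$.

\smallskip
\emph{Case A: $\spr(H^\alpha|_{J_\alpha})\ge u^3/8B^2$.} Suppose that $S_2\circ T_\alpha$ is heavy and $d_2$ has no prime factor above $u^2$. Then $d_2\mid\nu_{\alpha,\beta}$ for all $\beta$, so every $U_{\alpha,\beta}$ is a $4s$-sequence. Thus \ref{star} applies with $J=J_\alpha$ and $i=3$.

Otherwise, we claim that the test $(S^\alpha|_{J_\alpha},1)$ is imposed on $g_2$. If $S_2\circ T_\alpha$ is light, the test has type 3 and strength at least $u^3/16B^2$. If $S_2\circ T_\alpha$ is heavy, then a prime above $u^2$ divides $d_2$. By \ref{one}, the fibers of $S^\alpha$ have size at most $2Bk/u^2$, so the test has type 1 and strength at least $u/16B$. This proves the claim. Consequently $|J_{\alpha,1}|\ge|J_\alpha|/4$, and $L\circ P$ has spread at least $u^3/32B^2$ on $J_{\alpha,1}$. Again \ref{star} applies with $i=3$.

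\smallskip
\emph{Case B: $\spr(H^\alpha|_{J_\alpha})<u^3/8B^2$.} Now $H^\alpha$ is heavy, and therefore so are $H_1\circ P$, $H_2\circ T_\alpha$ and $S^\alpha$. By Lemma~\ref{structure}(3), every prime factor of $d_1d_2$ exceeds $u^2$. By \ref{two}, applied to a large fiber of $S^\alpha$, there is at most one such prime. We distinguish two subcases, and choose $\beta$ in each.

\emph{Subcase B1: $d_1=d_2=1$.} By Lemma~\ref{structure}(3), $S^\alpha$ is constant. Hence $J_\alpha=[k]$, and $J_{\alpha,\beta}=[k]$ for some $\beta$.

\emph{Subcase B2: $d_1d_2$ is a positive power of a prime $p>u^2$.} By \ref{one}, the fibers of $S^\alpha$ have size at most $2Bk/p$. We claim that
\begin{equation}\label{suited}
a(p)\in\{1,\alpha\}\qquad\text{and}\qquad\spr(S^\alpha|_{J_\alpha})\ge u^2/8B.
\end{equation}
If $p\mid d_1$, then $\alpha=a(p)$. We have $|J_\alpha|\ge k/4$ when $p\le u^3$, and $|J_\alpha|\ge k/4u$ when $p>u^3$, and \eqref{suited} follows. If instead $d_1=1$, then $S_1\circ P$ is constant, so $J_\alpha=[k]$ and
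\[p/2B\le\spr(S^\alpha)\le\spr(H^\alpha)<u^3/8B^2.\]
Thus $p\le u^3$ and $a(p)=1$, and \eqref{suited} follows again.

Take $\beta=b(p)$. By \eqref{suited}, $d_2\mid\nu_{\alpha,\beta}$, and the type 1 test $(S^\alpha|_{J_\alpha},\beta)$ has strength at least $u/16B$. So $|J_{\alpha,\beta}|\ge|J_\alpha|/4u$, which gives
\begin{equation}\label{remaining}
|J_{\alpha,\beta}|\ge u^2/32\qquad\text{and}\qquad\spr((L\circ P)|_{J_{\alpha,\beta}})\ge u/32B.
\end{equation}

In both subcases $d_2\mid\nu_{\alpha,\beta}$, so $U=U_{\alpha,\beta}$ is a non-trivial $4s$-sequence. Thus the tests for $g_3$ on $J=J_{\alpha,\beta}$ have type 2, and $|J|\ge u^2/32$. If $H_3\circ U$ is light, then $L\circ P$ has spread at least $u^2/32B^2$ on $J$, and \ref{star} applies with $i=2$.

Finally, suppose that $H_3\circ U$ is heavy, so that these tests have type 1. In Subcase B2, \eqref{remaining} lets us apply \ref{star} with $i=1$. In Subcase B1, we have $J=[k]$; let $d_3$ be the denominator of $U$ in layer 3. If $d_3>1$, then it has a prime factor above $u$, by Lemma~\ref{structure}(3). So $\spr(L\circ P)\ge u/2B$ by \ref{one}, and \ref{star} applies with $i=1$. If $d_3=1$, then $\Phi\circ P=\Psi^3\circ U$ is a non-trivial $8s$-sequence by Lemma~\ref{structure}(1). This exhausts all cases.
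\end{proof}

\section{Proof of Theorem 1}\label{final}

The iteration ends with a plain random choice.

\begin{lem}\label{base}
Let $B$ be as in Section~\ref{prelim}, let $r,s\le B$, and put $N=\exp(k/B^4)$. There is a map $\chi:[N]\to[r]$ such that $\chi\circ P$ takes all $r$ values for every non-trivial $s$-sequence $P$ in $[N]$.
\end{lem}
\begin{proof}
Choose $\chi$ uniformly at random. A non-trivial $s$-sequence takes at least $k/B$ distinct values, so $\chi\circ P$ misses an element of $[r]$ with probability at most $B\exp(-k/B^2)$. There are at most $N^{s+1}\le\exp(2k/B^3)$ sequences, and a union bound finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $B=\lceil8^r\log k\rceil$, and note that $B^{38}\le(8^r\log k)^{40}$. If $B>k^{1/50}$, the claimed bound is less than $e$, and there is nothing to prove. So we may assume that $B$ is as in Section~\ref{prelim}.

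Then $G=k^{3/4}/B^{31}\ge B^4$. For $i\in[r-1]$, put
\[N_i=\exp(G^{r-1-i}k/B^4),\qquad s_i=8^{i-1}.\]
For $i\le r-2$ we have $k\le\log N_i\le k^r\le e^B$ and $4s_i\le B$. So Proposition~\ref{step}, applied with $N=N_i$ and $s=s_i$, gives maps $\chi_i:[N_i]\to[r]$ and $\Phi_i:[N_i]\to[N_{i+1}]$. Lemma~\ref{base}, with $s=s_{r-1}$, gives a further map $\chi_{r-1}:[N_{r-1}]\to[r]$. Define
\[\widetilde\chi_i=\chi_i\circ\Phi_{i-1}\circ\dots\circ\Phi_1:[N_1]\to[r]\qquad(i\in[r-1]).\]
Since there are only $r-1$ of these maps, we can give each $n\in[N_1]$ a color
\[c(n)\in[r]\setminus\{\widetilde\chi_1(n),\dots,\widetilde\chi_{r-1}(n)\}.\]

A $k$-term arithmetic progression in $[N_1]$ is a non-trivial $1$-sequence $P$. Suppose that none of $\widetilde\chi_1\circ P,\dots,\widetilde\chi_{r-2}\circ P$ takes all $r$ values. By induction, $\Phi_{r-2}\circ\dots\circ\Phi_1\circ P$ is then a non-trivial $s_{r-1}$-sequence, so $\widetilde\chi_{r-1}\circ P$ takes all $r$ values. Thus in any event some $\widetilde\chi_i\circ P$ is onto $[r]$.

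For each color $\omega$ there is therefore a position $j$ with $\widetilde\chi_i(P(j))=\omega$, and at this position $c(P(j))\ne\omega$. So $P$ is not monochromatic. We conclude that
\[\log w(k;r)>\log N_1=\frac{k^{(3r-2)/4}}{B^{31(r-2)+4}}\ge\frac{k^{(3r-2)/4}}{(8^r\log k)^{40r}}.\]
The bound on $f_r(N)$ follows by inverting this.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{many}]
We have $40\log8<83.2<1000/12$. So $(8^r\log k)^{40}\le k^{1/12}$ when $r\le(\log k)/1000$ and $k$ is large. The first claim follows because $(3r-2)/4-r/12\ge r/2$ for $r\ge3$. The second follows from the first with $\lfloor(\log k)/1000\rfloor$ colors, since $w(k;r)$ is non-decreasing in $r$.
\end{proof}

\begin{rmk}\label{limit}
One might hope to use $t$ layers with $u\approx k^{1/(t+1)}$, gaining a factor of about $k^{t/(t+1)}$ per color and approaching the exponent $r-1$. For the analogue of \ref{c1}, the input of the last layer would have to be covered by lists of length about $u^{t-1}$. Lemma~\ref{global} gives lengths of about $D$ and $D^2$ after one and two layers, but about $D^4$ after three, because of the products $F_tF_{t'}$. This is why we stop at $t=3$. It is a limitation of our proof, and we have no reason to think that the exponent in Theorem~\ref{main} is sharp.
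\end{rmk}

\end{document}
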